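\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{claim}{Claim}

\begin{document}
\title[Non-geometric stability conditions]{Existence of non-geometric stability conditions on surfaces and threefolds with finite fundamental group}
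\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By means of rank-independent estimates for approximate Hermitian-Einstein metrics, we prove that every smooth projective surface or threefold with finite fundamental group has Bridgeland stability conditions for which no skyscraper sheaf is semistable.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a connected smooth complex projective variety of dimension $n$, and let $K(X)$ be its numerical Grothendieck group, with a fixed norm. A stability condition $\sigma=(Z,\cP)$ on $D^b(X)$, in the sense of Bridgeland (\cite{Br1}), consists of a homomorphism $Z:K(X)\to\C$ and a slicing $\cP$ such that $Z(E)\in\R_{>0}e^{i\pi\phi}$ for $0\ne E\in\cP(\phi)$. We always require the support property
\begin{equation}
\|[E]\|\le C|Z(E)|\qquad\text{for all semistable }E .
\end{equation}
These stability conditions form a complex manifold $\Stab(X)$. One calls $\sigma$ geometric if the skyscraper sheaves $\cO_x$ are all stable of the same phase. Geometric stability conditions were constructed on surfaces by Bridgeland (\cite{Br2}) and by Arcara and Bertram (\cite{AB}). A construction for threefolds was proposed by Bayer, Macr\`i and Toda (\cite{BMT}), and the existence problem was recently solved in all dimensions by C. Li (\cite{Li}), see also \cite{LLL}, \cite{Ch}.

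Much less is known about non-geometric stability conditions. Fu, Li and Zhao (\cite{FLZ}) proved that there are none if the Albanese morphism of $X$ is finite, and they asked whether they exist on all other varieties (\cite[Question 4.11]{FLZ}). The known examples come from special objects or special curves: spherical bundles on K3 surfaces (\cite{Br2}), exceptional bundles and collections, and negative rational curves (Tramel and Xia \cite{TX}). We refer to Dell (\cite{De}) for a survey, and to Dutta (\cite{Du}) for recent examples among product-quotient surfaces. On the other hand, Dell showed that on certain regular surfaces of Beauville type the geometric stability conditions fill a whole connected component. These surfaces have infinite fundamental group.

In this paper we answer the question of Fu, Li and Zhao for all surfaces and threefolds with finite fundamental group. On such a variety there are finitely many irreducible flat bundles, which we denote by $V_1=\cO_X,V_2,\dots,V_k$.

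\begin{theorem}\label{main}
Let $X$ be a smooth projective surface or threefold with finite fundamental group. Then some connected component of $\Stab(X)$ contains both a geometric stability condition and a stability condition for which no $\cO_x$ is semistable.

More precisely, there are homomorphisms $Z_0:K(X)\to\C$ and $\lambda:K(X)\to\R$, with $Z_0(\cO_X)=0$ and $\lambda(\cO_X)>0$, such that for every $R\ge2$ this component contains a continuous family $\tau_{\delta,\theta}$, $0<\delta\le\delta_0(R)$, $|\theta|\le R$, with the following properties.

(1) The central charge of $\tau_{\delta,\theta}$ is $Z_0+\delta e^{i\pi\theta}\lambda$.

(2) Each $V_i$ is stable of phase $\theta$. The masses of the stable objects other than shifts of the $V_i$ have a positive lower bound independent of $(\delta,\theta)$.

(3) No $\cO_x$ is semistable for $\tau_{\delta,6/5}$.
\end{theorem}

So $\cO_X$ becomes massless as $\delta\to0$, and one can walk around this boundary point. The difficulty is that $\cO_X$ is in general neither exceptional nor spherical. The Riemann-Roch formula then does not exclude stable objects of very large rank whose normalized classes tend to $[\cO_X]$, and such objects would destroy the support property. We exclude them by an analytic argument. An approximate Hermitian-Einstein metric on a semistable bundle of this kind has small Yang-Mills energy per unit rank. On a simply connected surface, this forces the bundle to have almost as many maps to $\cO_X$ as the trivial bundle of the same rank. The rest of the proof uses the mass-Hom bound of \cite{LLL} and, for threefolds, the recent preprints of Cheng and Feyzbakhsh (\cite{CF}) and of Li, Liu, Perry and Zhao (\cite{LLPZ}). We do not treat the case $n\ge4$.

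On a Calabi-Yau threefold, mirror symmetry predicts a conifold point where $\cO_X$ is massless, and whose monodromy is the spherical twist $T_{\cO_X}$ of Seidel and Thomas (\cite{ST}). Analogous statements for stability manifolds are known for K3 surfaces (\cite{Br2}) and for the local projective plane (\cite{BM}), whereas a general spherical twist need not preserve a connected component (\cite{OY}). Theorem \ref{main} leads to the following corollary.

\begin{corollary}\label{cy}
Let $X$ be a simply connected smooth projective threefold with trivial canonical bundle, and let $H$ be very ample. Then $T_{\cO_X}$ preserves the connected component of $\Stab(X)$ which contains the large volume stability conditions of $(X,H)$ constructed in \cite{Li}, \cite{LLL}.
\end{corollary}

For a polarized surface $(X,H)$, the Le Potier function $\Phi_{X,H}$ is the smallest upper semicontinuous function such that
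\[
\frac{\ch_2(G)}{H^2\rk G}\le\Phi_{X,H}\Big(\frac{H\cdot c_1(G)}{H^2\rk G}\Big)
\]
for all slope semistable torsion-free sheaves $G$. In connection with their question, Fu, Li and Zhao conjectured that $\Phi_{X,H}$ is discontinuous at $0$ whenever $H^1(X,\cO_X)=0$. Dell's surfaces are counterexamples. Our estimates prove the conjecture when the fundamental group is finite.

\begin{theorem}\label{lp}
Let $(X,H)$ be a polarized surface with finite fundamental group. Then $\Phi_{X,H}(0)=0$, and there is $\epsilon>0$ such that $\Phi_{X,H}(x)\le-\epsilon$ for $0<|x|<\epsilon$.
\end{theorem}

Section 2 contains the analytic estimates and the proof of Theorem \ref{lp}. In Section 3 we collect what we need about stability conditions. Theorem \ref{main} is proved in Section 4, and Corollary \ref{cy} in Section 5.

\section{Analytic estimates independent of the rank}

For an ample divisor $H$, set $v_i=H^{n-i}\ch_i/H^n$ and $\mu=v_1/v_0$. If $G$ is a $\mu$-semistable torsion-free sheaf of rank $r$, we define
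\[
e(G)=r\mu(G)^2-v_2(G).
\]
The Bogomolov inequality and the Hodge index theorem give
\begin{equation}\label{bog}
e(G)\ge\tfrac12r\mu(G)^2,\qquad \|c_1(G)\|^2\le Cr\,e(G).
\end{equation}
Constants $C,c>0$ may change from line to line, but they never depend on the sheaf or on its rank. We write $|\cdot|$ for the Hilbert-Schmidt norm.

The first lemma is an $L^2$ version of the holonomy argument which shows that simply connected manifolds have finite K-area (Gromov \cite{Gr}).

\begin{lemma}\label{gauge}
Let $M$ be a compact simply connected Riemannian manifold. Let $E$ be a Hermitian bundle of rank $r$ on $M$, with a unitary connection of curvature $F$. Then there is a smooth section $s$ of $\Hom(\C^r,E)$, of operator norm at most $1$, such that
\begin{equation}\label{g0}
\int_M|\nabla s|^2+\int_M(r-|s|^2)\le C\int_M|F|^2,
\end{equation}
where $C$ depends only on $M$.
\end{lemma}

\begin{proof}
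Set $Y=\int_M|F|^2$, and fix $\epsilon$ with $10\epsilon$ smaller than the convexity radius. For $d(x,y)\le8\epsilon$, let $\gamma_{yx}:[0,1]\to M$ be the minimal geodesic from $y$ to $x$, and let $P_{xy}:E_y\to E_x$ be the parallel transport along it. For $f\ge0$ we have the segment inequality (cf. \cite{CC})
\begin{equation}\label{seg}
\iint_{d(x,y)\le8\epsilon}\int_0^1f(\gamma_{yx}(t))\,dt\,dx\,dy\le C\int_Mf .
\end{equation}
Indeed, for $t\ge\frac12$ the map $x\mapsto\gamma_{yx}(t)$ is injective with Jacobian bounded below, and the case $t\le\frac12$ is symmetric.

The variation formula for parallel transport gives
\[
|\nabla_xP_{xp}|\le C\int_0^1|F|(\gamma_{px}(t))\,dt,
\]
because multiplication by unitary maps preserves $|\cdot|$. By (\ref{seg}), the integral of $|\nabla_xP_{xp}|^2$ over $d(x,p)\le8\epsilon$ is at most $CY$. For three points at mutual distances at most $4\epsilon$, put $h(x,q,p)=|P_{xq}P_{qp}-P_{xp}|$. Differentiating along $\gamma_{qx}$, we get
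\[
h(x,q,p)\le C\int_0^1|\nabla P_{\cdot\,p}|(\gamma_{qx}(t))\,dt .
\]
So the integral of $h^2$ over all such triples is at most $CY$, again by (\ref{seg}).

Cover $M$ by finitely many balls $B_i$ of radius $\epsilon$. By averaging over $\prod B_i$, we find points $p_i\in B_i$ such that
\[
\int_{B_i}|\nabla_xP_{xp_i}|^2\le CY,\qquad\int_{B_i\cap B_j}h(x,p_j,p_i)^2\le CY,\qquad h(p_i,p_j,p_l)^2\le CY
\]
for all distinct indices whose balls have a common point. The nerve of the cover is homotopy equivalent to $M$. Transporting one unitary frame along a spanning tree of the nerve, we obtain unitary maps $g_i:\C^r\to E_{p_i}$. The loop determined by an edge $ij$ is a product of conjugates of boundaries of triangles, and this expression does not depend on $E$. The function $|U-1|$ on the unitary group is subadditive and invariant under conjugation. Hence $|P_{p_jp_i}g_i-g_j|^2\le CY$. The unitary frames $u_i(x)=P_{xp_i}g_i$ on $B_i$ therefore satisfy
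\[
\int_{B_i}|\nabla u_i|^2\le CY,\qquad\int_{B_i\cap B_j}|u_i-u_j|^2\le CY .
\]
Let $\{\chi_i\}$ be a partition of unity subordinate to the cover, and set $s=\sum\chi_iu_i$. On $B_j$ we have $\nabla s=\sum\chi_i\nabla u_i+\sum d\chi_i\otimes(u_i-u_j)$. Moreover $r-|s|^2=\frac12\sum\chi_i\chi_j|u_i-u_j|^2$. This proves (\ref{g0}).
\end{proof}

We use the following theorem. If $E$ is a $\mu$-semistable holomorphic bundle and $\omega\in c_1(H)$ is a K\"ahler form, then for every $\epsilon>0$ there is a Hermitian metric on $E$ with
\begin{equation}\label{he}
\max|\sqrt{-1}\Lambda_\omega F-2\pi n\mu(E)\,\mathrm{Id}|<\epsilon .
\end{equation}
This is due to Kobayashi (\cite{Ko}) in the projective case. For proofs on arbitrary compact K\"ahler manifolds, see Jacob (\cite{Ja}) and J. Li and X. Zhang (\cite{LZ}).

\begin{lemma}\label{sections}
Let $(M,H)$ be a simply connected polarized surface, and let $W$ be a holomorphic bundle on $M$. There is a constant $C$ such that every $\mu$-semistable bundle $E$ of rank $r$ satisfies
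\[
h^0(E\otimes W)\le r\,h^0(W)+C\,e(E).
\]
\end{lemma}

\begin{proof}
Fix a metric on $W$, and give $E$ a metric as in (\ref{he}) with $\epsilon\le1$. By the Chern-Weil formula,
\begin{equation}\label{cw}
Y=\int_M|F|^2=\int_M|\Lambda_\omega F|^2-8\pi^2\ch_2(E)\longrightarrow8\pi^2H^2e(E)\qquad(\epsilon\to0).
\end{equation}
Put $\kappa=1+|\mu(E)|$. A holomorphic section $\xi$ of $E\otimes W$ satisfies $\triangle|\xi|^2\ge-C\kappa|\xi|^2$ by the Bochner formula. Moser iteration in real dimension $4$ gives $\sup|\xi|^2\le C\kappa^2\|\xi\|_{L^2}^2$. This bounds the operator norm of the evaluation map at a point $x$. So, if $\xi_1,\dots,\xi_N$ is an orthonormal basis of $H^0(E\otimes W)$ and $A$ is any linear map defined on the fibre at $x$, then
\begin{equation}\label{berg}
\sum_l|A\xi_l(x)|^2\le C\kappa^2|A|^2 .
\end{equation}
Taking $A=\mathrm{Id}$, we get $N\le C\kappa^2r$. By (\ref{bog}), this proves the lemma if $|\mu(E)|\ge1$.

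Suppose $|\mu(E)|\le1$, and take $s$ from Lemma \ref{gauge}. The operator
\[
T=s^*\otimes\mathrm{Id}:H^0(E\otimes W)\to L^2(\C^r\otimes W)
\]
has norm at most $1$. Apply (\ref{berg}) to $(1-ss^*)^{1/2}\otimes\mathrm{Id}$ and to $\bar\partial s^*\otimes\mathrm{Id}$. By (\ref{g0}),
\[
N-\sum_l\|T\xi_l\|^2\le CY,\qquad\sum_l\|\bar\partial(T\xi_l)\|^2\le CY .
\]
Let $\Pi$ be the orthogonal projection onto $\C^r\otimes H^0(W)$. Since $\Pi T$ has norm at most $1$ and rank at most $rh^0(W)$, we have $\sum\|\Pi T\xi_l\|^2\le rh^0(W)$. We also have $\|(1-\Pi)f\|^2\le C\|\bar\partial f\|^2$, where $C^{-1}$ is the first positive eigenvalue of $\bar\partial^*\bar\partial$ on $W$. Hence $N\le rh^0(W)+CY$, and we conclude by (\ref{cw}).
\end{proof}

The next proposition turns this upper bound into a lower bound.

\begin{proposition}\label{maps}
Let $(M,H)$ be a simply connected polarized surface. Let $G$ be a sheaf of rank $r$ with a filtration whose quotients $G_l$ are torsion-free and $\mu$-semistable, and put $e=\sum e(G_l)$. Then
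\begin{equation}\label{lower}
\hom(G,\cO_M)\ge r-C(e+\sqrt{re}),
\end{equation}
where $C$ depends only on $(M,H)$. One constant $C$ serves for all $M$ in a small closed ball of smooth members of a very ample linear system on a simply connected polarized threefold.
\end{proposition}

\begin{proof}
Choose $m$ such that $\cO(m)=\cO(mH)$ is globally generated and has no higher cohomology, and put $p=h^0(\cO(m))$. A set of $q$ generating sections gives an exact sequence of bundles
\begin{equation}\label{euler}
0\to\cO\to\cO(m)^{\oplus q}\to W\to0 .
\end{equation}
Since $H^1(\cO)=0$, we have $h^0(W)=qp-1$. The bundles $G_l^*$ and $G_l^{**}$ are semistable, and $e(G_l^*)=e(G_l^{**})\le e(G_l)$. Since $h^0(K_M(-m))=0$, Lemma \ref{sections} gives
\[
\hom(G,W)\le r(qp-1)+Ce,\qquad\ext^2(G,\cO(m))=h^0(G\otimes K_M(-m))\le Ce .
\]
We have $v_2(G)\ge-e$, and $\|c_1(G)\|\le C\sqrt{re}$ by (\ref{bog}). So the Riemann-Roch formula yields $\hom(G,\cO(m))\ge rp-C(e+\sqrt{re})$. By (\ref{euler}),
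\[
\hom(G,\cO)\ge q\hom(G,\cO(m))-\hom(G,W),
\]
and (\ref{lower}) follows.

For the last assertion, take $\omega$, the sequence (\ref{euler}), the bundle $K_M$ and their metrics to be restrictions from the threefold. The surfaces in the ball are diffeomorphic, with uniformly equivalent metrics. So the constant in (\ref{g0}) and the Sobolev constant are uniform. The dimensions $h^0(W)$ and $h^0(K_M(-m))$ are constant, so the first positive eigenvalues used in Lemma \ref{sections} vary continuously.
\end{proof}

From now on $\pi_1(X)$ is finite, $\varpi:\tilde X\to X$ is the universal cover, and
\[
\cV=\varpi_*\cO_{\tilde X}=\bigoplus_iV_i^{\oplus\rk V_i}.
\]
The $V_i$ are pairwise non-isomorphic $\mu$-stable bundles with $\ch(V_i)=\rk V_i$. They satisfy $\Ext^1(V_i,V_j)=0$, because $H^1(\tilde X,\cO)=0$.

\begin{proof}[Proof of Theorem \ref{lp}]
The Bogomolov inequality and the sheaf $\cO_X$ show that $\Phi_{X,H}(0)=0$. Let $G$ be semistable of rank $r$, with $|\mu(G)|\le\epsilon$ and $v_2(G)\ge-\epsilon r$. Then $e(G)\le(\epsilon^2+\epsilon)r$. If $\epsilon$ is small, Proposition \ref{maps}, applied to $\varpi^*G$ and to its dual, gives $\Hom(G,\cV)\ne0$ and $\Hom(G^*,\cV)\neq0$. Hence $\mu(G)=0$.
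\end{proof}

\section{Preliminaries on stability conditions}

The stable factors of an object are the Jordan-H\"older factors of its Harder-Narasimhan (HN) factors. The mass $m_\sigma(E)$ is the sum of $|Z|$ over them, and $\phi^\pm(E)$ are their largest and smallest phases. We use Bridgeland's deformation theorem in the following form (\cite[Theorem 7.1]{Br1}, \cite[Appendix A]{BMS}). Let $0<\epsilon<\frac18$, and suppose that $|Z'(E)-Z(E)|<\sin(\pi\epsilon)|Z(E)|$ for all $\sigma$-stable $E$. Then $\sigma$ deforms, uniquely and continuously in $Z'$, to a stability condition with central charge $Z'$, and $\phi^\pm$ change by at most $\epsilon$. The next lemma is well known.

\begin{lemma}\label{heart}
If $\Im(e^{-i\pi\psi}Z)$ is constant along a path in $\Stab(X)$, then so is the heart $\cP(\psi,\psi+1]$.
\end{lemma}

\begin{proof}
We may take $\psi=0$ and compare two points whose slicings $\cP,\cP'$ are at distance less than $\frac18$. Let $E\in\cP'(\phi)$ with $0<\phi\le1$. If the part $D$ of $E$ in $\cP(\le0)$ is nonzero, it is a quotient of $E$ in $\cP'(-\frac12,\frac12]$. Then $\Im Z'(D)>0\ge\Im Z(D)$, which is absurd. In the same way $E$ has no part in $\cP(>1)$. Finally, an inclusion of hearts of bounded t-structures is an equality.
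\end{proof}

Let $n\in\{2,3\}$, and put $v_3=0$ if $n=2$. We recall tilt stability (\cite{BMT}, \cite{BMS}, \cite{MS}). Define $v_i^\beta$ like $v_i$, using $\ch^\beta=e^{-\beta H}\ch$. Let $\Coh^\beta$ be the tilt of $\Coh(X)$ at the slope $\beta$. For a fixed $\alpha\ge1$, set
\[
I_\beta=v_2^\beta-\tfrac{\alpha^2}{2}v_0,\qquad\nu=I_\beta/v_1^\beta,\qquad\Delta=(v_1^\beta)^2-2v_0v_2^\beta .
\]
Objects of $\Coh^\beta$ have HN filtrations for the slope $\nu$, and we call the factors tilt factors. Let $\cA_\beta$ be the heart generated by the tilt semistable $G$ with $\nu(G)>0$ and by the shifts $G[1]$ of those with $\nu(G)\le0$.

By \cite[Theorem 3.5]{BMS} (see \cite{MS} for surfaces), tilt semistable objects satisfy $\Delta\ge0$ and $H^{n-2}(\ch_1^2-2\ch_0\ch_2)\ge-C(v_1^\beta)^2$. Since $2v_0v_2^\beta=\alpha^2v_0^2+2v_0I_\beta\ge-I_\beta^2$, these inequalities and the Hodge index theorem give
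\begin{equation}\label{tilt}
\alpha|v_0|\le v_1^\beta+2|I_\beta|,\qquad\|\ch_1^\beta\|\le C(v_1^\beta+|I_\beta|),\qquad\sqrt\Delta\le v_1^\beta+|I_\beta|,
\end{equation}
with $C$ independent of $\alpha$ and $\beta$. By \cite[Corollary 3.11]{BMS}, a $\mu$-stable bundle with $\Delta=0$ is tilt stable, after the shift which puts it in $\Coh^\beta$. This applies to the bundles $V_i(m)$.

Following Halpern-Leistner and Robotis (\cite{HR}), we say that $\sigma$ has a mass-Hom bound if for every $A\in D^b(X)$ there is $C_A$ with $\hom(A,E)\le C_Am_\sigma(E)$ for all $E$. Such a bound implies the support property on all of $K(X)$ (\cite{Ch}). We now fix a geometric stability condition $\sigma=(Z,\cP)$ with a mass-Hom bound.

\medskip

{\it The case $n=2$.} Take any ample $H$, and let $\alpha=1$, $\beta=-\alpha$. Let $\sigma$ have heart $\cA_{\beta}$ and central charge $Z=v_1^{\beta}+iI_{\beta}$. This is the usual tilt stability condition with all phases lowered by $\frac12$. So $\cO_x$ has phase $\frac12$ and $V_i[1]$ has phase $1$. It has a mass-Hom bound by \cite[Section 7]{LLL}.

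\medskip

{\it The case $n=3$.} Let $H$ be very ample, and let $N$ be the normal bundle of the projective embedding chosen in \cite{CF}. We use the following three results.

(i) (\cite{Li}; \cite[Sections 6 and 7]{LLL}) For $a\gg0$ and $b\in\R$ there is a continuous family of stability conditions $\sigma^X_{a,b}$ with central charges $-\int_Xe^{-(b+ia)H}\mathrm{td}(N)^{-1}\ch$. They have mass-Hom bounds, and all $\cO_x$ are stable of phase $1$.

(ii) (\cite[Theorem 1.2]{CF}) For rational $a\gg0$ and rational $b$, the heart of $\sigma^X_{a,b}$ is the double tilt of $\Coh(X)$, first at the slope of the class $B=bH+\frac12c_1(N)$, and then at the value $0$ of the slope $\Im Z/H^2\ch_1^B$.

(iii) (\cite[Theorem 1.1]{LLPZ}) There is $C_0=C_0(X,H)$ such that, for all $\alpha$ and $\beta$, tilt semistable objects satisfy $\alpha^2\Delta+4(v_2^\beta)^2\ge6v_1^\beta(v_3^\beta-C_0\sqrt\Delta)$. When $\nu$ is finite, this can be written as
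\begin{equation}\label{bmt}
v_3^\beta\le\tfrac{\alpha^2}{6}v_1^\beta+\tfrac23\nu\,v_2^\beta+C_0\sqrt\Delta .
\end{equation}

Choose $H$ so that $K_X+H=2L$ for a line bundle $L$. If $K_X$ is trivial, take instead any very ample $H$ and $L=\cO_X$. In both cases $B=L+\beta H$, where $\beta-b$ is a rational constant. Fix a large rational $a$. Let $\sigma_\beta$ be $\sigma^X_{a,b}\otimes L^{-1}$, with its central charge divided by $H^3$. This charge is
\[
Z^\beta=-v_3^\beta+\tfrac{a^2}{2}v_1^\beta-\gamma\cdot\ch_1^\beta+iaI_\beta,\qquad\gamma=\frac{\ch_2(N)}{12H^3},\quad\alpha^2=\tfrac{a^2}{3}-2H\cdot\gamma ,
\]
and for rational $\beta$ the heart of $\sigma_\beta$ is $\cA_\beta$. If $G$ is tilt semistable with $|\nu(G)|\le1$, then (\ref{tilt}) and (\ref{bmt}) give $\Re Z^\beta(G)\ge(\frac{a^2}{2}-\frac{\alpha^2}{6}-2\alpha-C)v_1^\beta(G)$. So we can take $a$ so large that, for all $\beta$,
\begin{equation}\label{pos}
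\Re Z^\beta(G)>0\qquad\text{if $G$ is tilt semistable and }|\nu(G)|\le1 .
\end{equation}
Put $\sigma=\sigma_{-\alpha}$. We have $V_i\in\cA_\beta$ for $\beta<-\alpha$, and $V_i[1]\in\cA_\beta$ for $-\alpha<\beta<0$. By continuity, $V_i[1]\in\cP[1,2]\cap\cP[0,1]=\cP(1)$.

\medskip

In both cases we write $\cA=\cP(0,1]$, $m=m_\sigma$ and $S_i=V_i[1]\in\cP(1)$. Define
\[
\rho(E)=\|[E]\|+\sum_{i,l}\big(\ext^l(S_i,E)+\ext^l(E,S_i)\big).
\]
This function is subadditive in exact triangles. For semistable $E$, a comparison of phases and Serre duality show that only boundedly many $l$ contribute. So the mass-Hom bound and Serre duality give
\begin{equation}\label{rho}
\rho(E)\le C\,m(E)\qquad\text{for all }E\in D^b(X).
\end{equation}

We now carry Proposition \ref{maps} over to tilt stability. The passage from a threefold to a surface is in the spirit of \cite{FKLR}.

\begin{lemma}\label{tiltmaps}
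Let $\beta_j\to-\alpha$, $\eta_j\to0$ and $r_j>0$. Let $F_j\in\Coh^{\beta_j}$ have all its tilt factors of slope in $[-\eta_j,\eta_j]$, and suppose that $(v_0,v_1,v_2)(F_j)/r_j\to(1,0,0)$. Then
\[
\ch_1(F_j)=o(r_j),\qquad\hom(F_j,\cV)\ge r_j-o(r_j).
\]
\end{lemma}

\begin{proof}
We drop the index $j$. Let $T$ and $U$ be the cohomology sheaves of $F$ in degrees $0$ and $-1$. The last $\mu$-HN factor of $T$ is a quotient of $F$ in $\Coh^\beta$, so it has $\nu\ge-\eta$. If its slope is $\beta+t$, the Bogomolov inequality gives $(t^2-\alpha^2)/2t\ge-\eta$, hence $t\ge\alpha-\eta$. So all slopes of $T$ are at least $-o(1)$. The slopes of $U$ are at most $\beta$. From $v_1(T)-v_1(U)=o(r)$ and $\rk T-\rk U=r+o(r)$ we obtain $\rk U=o(r)$ and $v_1(T)=o(r)$.

Let $Q$ be the quotient of $T$ formed by its $\mu$-HN factors $Q_l$ of slope at most $t_j$. If $t_j\to0$ slowly enough, then $\rk Q=r+o(r)$. Since $Q$ is a quotient of $F$ in $\Coh^\beta$, we have $I_\beta(Q)\ge-o(r)$, that is, $v_2(Q)\ge-o(r)$. Therefore
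\[
\sum_le(Q_l)=o(r),
\]
and $\ch_1(Q)$ and $v_2(Q)$ are $o(r)$ by (\ref{bog}). The kernel of $F\to Q$ in $\Coh^\beta$ has $v_1^\beta=o(r)$ and $I_\beta=o(r)$, and its tilt factors have $\nu\le\eta$. So the sum of $v_1^\beta+|I_\beta|$ over these factors is $o(r)$, and (\ref{tilt}) gives $\ch_1(F)=o(r)$.

If $n=2$, Proposition \ref{maps} gives $\hom(F,\cV)\ge\hom(\varpi^*Q,\cO)\ge r-o(r)$.

If $n=3$, fix an integer $d>2\alpha$ with $d\varpi^*H$ very ample, and fix a ball in $|d\varpi^*H|$ as in Proposition \ref{maps}. Its members are simply connected by the Lefschetz theorem. We use Langer's restriction inequality (\cite[Theorem 3.1]{La}, in characteristic $0$). For a semistable torsion-free $G$ and a general member $M$, the ranks $r_p$ and the slopes $\mu_p$ of the HN factors of $G|_M$ satisfy
\[
\sum_{p<q}r_pr_q(\mu_p-\mu_q)^2\le C\,\varpi^*H\cdot(\ch_1^2-2\ch_0\ch_2)(G).
\]
The left side is $\rk G\sum r_p(\mu_p-\mu(G))^2$, and the right side is at most $C\rk G\cdot e(G)$. So the sum of $e$ over the HN factors of $G|_M$ is at most $Ce(G)$. Choose $M$ in our ball which is general for all the sheaves $\varpi^*Q_l$. Then Proposition \ref{maps} gives
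\[
\hom(\varpi^*F,\cO_M)\ge\hom(\varpi^*Q|_M,\cO_M)\ge r-o(r).
\]
The obstruction to lifting a map $\varpi^*F\to\cO_M$ to $\cO_{\tilde X}$ lies in $\Hom(F,\cV(-d)[1])$. Since $d>2\alpha$, the object $\cV(-d)[1]$ is tilt semistable with $\nu\le-c<0$. So this group vanishes for large $j$, and the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{main}}

We call a stable object \emph{ordinary} if it is not a shift of one of the $S_i$. The proof rests on the following claim.

\begin{claim}
The objects $S_i$ are $\sigma$-stable. There are $\Lambda,\eta,c>0$ such that $\ell=v_3-\Lambda v_1$ satisfies $\ell(E)\ge c|Z(E)|$ for every ordinary $\sigma$-stable $E$ with phase in $[1-\eta,1+\eta]$.
\end{claim}

We first deduce the theorem. The deformation is of the kind studied by Broomhead, Pauksztello, Ploog and Woolf (\cite{BPPW}), but we argue directly. Assume $\eta<\frac14$, and set
\[
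Z_0=-\ell+i\Im Z,\qquad\lambda=\Re Z+\ell,\qquad Z_u=Z_0+u\lambda\quad(u\in\C).
\]
Then $Z_1=Z$, $Z_u(S_i)=uZ(S_i)$ and $Z_u(\cO_x)=Z(\cO_x)$. We say that a stability condition with central charge $Z_u$ is \emph{$K$-good} if the $S_i$ are stable of a common phase, and
\begin{equation}\label{good}
\rho(E)\le K|Z_u(E)|\qquad\text{for every ordinary stable }E .
\end{equation}
Since $K(X)$ is a lattice, ordinary stable objects then have mass at least $c/K$.

\medskip

{\it Step 1. The path $Z_u$, $0<u\le1$, lifts to a path through $\sigma$ of $K$-good stability conditions with heart $\cA$, where $K$ is independent of $u$.}

As long as the lift exists, its heart is $\cA$ by Lemma \ref{heart}. The stable objects of phase $1$ are the simple objects of $\cA$ with $\Im Z=0$, so they do not depend on $u$. We have $\Re Z_u=u\Re Z-(1-u)\ell$. By the Claim,
\begin{equation}\label{near}
-\Re Z_u(G)\ge c\,|Z(G)|
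\end{equation}
for all ordinary $\sigma$-stable $G$ with phase in $[1-\eta,1+\eta]$. With (\ref{rho}), this gives (\ref{good}) in phase $1$.

Let $E\in\cA$ be $Z_u$-stable with $\Im Z(E)>0$. It has no subobject of phase $1$, so its $\sigma$-stable factors have phases in $(0,1)$ and are ordinary. Cut its $\sigma$-HN filtration into a subobject $A$ with phases greater than $1-\eta$, a middle part $A'$, and a quotient $D$ with phases less than $\eta$. By (\ref{near}),
\[
-\Re Z_u(A)\ge c\,m(A),\qquad m(A')\le C\Im Z(E),\qquad\Re Z_u(D)\ge c\,m(D).
\]
Since $E$ is $Z_u$-stable, one of $A$ and $D$ is zero. As $|Z_u(A')|\le Cm(A')$, it follows that $m(E)\le C|Z_u(E)|$. This proves (\ref{good}). In particular the constant in the support property stays bounded while $u$ stays away from $0$. So the lift extends to all of $(0,1]$.

\medskip

{\it Step 2. For each $K$ there are $K'$ and $\delta(K)>0$ with the following property. Let $\tau$ be $K$-good with central charge $Z_u$, where $|u|=\delta\le\delta(K)$, and let $u'=e^{i\pi t}u$ with $|t|\le\frac1{20}$. Then $\tau$ deforms to a $K'$-good $\tau'$ with central charge $Z_{u'}$, and phases change by at most $\epsilon=\frac1{19}$.}

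The ratio $|Z_{u'}-Z_u|/|Z_u|$ is at most $2\sin\frac{\pi}{40}<\sin\pi\epsilon$ on the $S_i$, and at most $CK\delta$ on ordinary stable objects. So $\tau'$ exists for small $\delta$. If $E$ is $\tau'$-semistable, its $\tau$-stable factors have phases within $\epsilon$ of its $\tau'$-phase. Projecting on the direction of $Z_{u'}(E)$, we get
\begin{equation}\label{mass}
|Z_{u'}(E)|\ge(\cos\pi\epsilon-\sin\pi\epsilon)\,m_\tau(E)\ge\tfrac12m_\tau(E).
\end{equation}

The $\tau'$-stable factors $G$ of $S_i$ have phases in an interval of length $2\epsilon$. So $|Z_{u'}(G)|\le C\delta$, and $m_\tau(G)\le C\delta$ by (\ref{mass}). For small $\delta$, therefore, $G$ has no ordinary $\tau$-stable factor. In view of the phases, it is an iterated extension of the unshifted objects $S_l$. Since $\Ext^1(S_l,S_{l'})=0$, each $G$ is one of the $S_l$, and $S_i$ is the direct sum of its factors. Thus the $S_i$ are $\tau'$-stable, and their common phase has increased by $t$.

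Let $E$ be an ordinary $\tau'$-stable object. After a shift, its $\tau$-stable factors are $n_i$ copies of $S_i$, for $1\le i\le k$, and some ordinary objects $G_l$. They all lie in one heart of $\tau$. By (\ref{good}) and (\ref{mass}),
\[
\sum_l\rho(G_l)\le2K|Z_{u'}(E)| .
\]
Suppose $n_i>0$. The function $\hom(S_i,-)-\ext^1(S_i,-)$ is superadditive on short exact sequences in this heart. Hence $\hom(S_i,E)\ge n_i-\sum\rho(G_l)$, and in the same way $\hom(E,S_i)\ge n_i-\sum\rho(G_l)$. But $E$ and $S_i$ are non-isomorphic $\tau'$-stable objects, so one of these two spaces is zero. Therefore $n_i\le\sum\rho(G_l)$, and (\ref{good}) holds for $\tau'$ with $K'=2K(1+\sum\rho(S_i))$.

\medskip

{\it Step 3.} Let $\tau_{\delta,0}$ be the point $u=\delta$ of the path in Step 1. Given $R$, we apply Step 2 a fixed number of times in each direction, which is possible for all small $\delta$. We obtain $K(R)$-good stability conditions $\tau_{\delta,\theta}$, $|\theta|\le R$. They depend continuously on $(\delta,\theta)$, since they are lifts of a continuous family of paths through a local homeomorphism. Properties (1) and (2) hold by construction.

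We have $\cO_x\in\cA$, and $\theta=\frac65$ is reached in $24$ steps. So $\phi^+(\cO_x)\le1+\frac{24}{19}<\frac52$ for $\tau_{\delta,6/5}$. Suppose that $\cO_x$ is semistable, of phase $\phi$. Since $\Hom(\cO_X,\cO_x)\ne0$, we get $\frac65\le\phi<\frac52$. But $Z_u(\cO_x)=Z(\cO_x)$, so $\phi\in\frac12+2\mathbb Z$ if $n=2$, and $\phi\in1+2\mathbb Z$ if $n=3$. This contradiction proves (3).

\medskip

It remains to prove the Claim. Let $E_j$ be $\sigma$-stable objects whose phases tend to $1$, and put $r_j=|Z(E_j)|$. Constant sequences are allowed. If $[E_j]/r_j$ converges to $w\in K(X)_\R$, we call $w$ a \emph{limit class}. It satisfies $Z(w)=-1$. By the support property, the set $\cC$ of limit classes is compact.

\begin{lemma}\label{limit}
Every limit class satisfies $v_1(w)\le0$. Suppose that $v_1(w)=0$ and $v_3(w)\le0$. Then $v_3(w)=0$, and there is $x>0$ such that
\[
Z(w)=xZ(\cO_X[1]),\qquad\hom(E_j,\cV[1])\ge xr_j-o(r_j).
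\]
\end{lemma}

\begin{proof}
We first construct $\beta_j\to-\alpha$, $\eta_j\to0$ and $F_j\in\Coh^{\beta_j}$ with tilt slopes in $[-\eta_j,\eta_j]$, such that
\begin{equation}\label{approx}
v_0,\ \ch_1\text{ and }v_2\text{ of }[E_j]+[F_j]\text{ are }o(r_j).
\end{equation}
If $n=2$, take $\beta_j=-\alpha$ and $F_j=E_j[-1]$.

Let $n=3$. Stability is an open condition, so we can choose rational $\beta_j>-\alpha$ tending to $-\alpha$ such that $E_j$ is $\sigma_{\beta_j}$-stable, with phase $\phi_j\to1$. The masses for $\sigma_{\beta_j}$ and for $\sigma$ are uniformly comparable. Since $I_{\beta_j}(E_j)=o(r_j)$, we can choose $\eta_j\to0$ with $I_{\beta_j}(E_j)=o(\eta_jr_j)$. We now drop the index $j$.

Case 1, $\phi\le1$. There is an exact sequence $0\to F'[1]\to E\to T\to0$ in $\cA_\beta$, where the tilt factors of $F'$ have $\nu\le0$ and those of $T$ have $\nu>0$. The last tilt factor of $T$ is a quotient of $E$ in $\cA_\beta$. So it has $\Re Z^\beta<0$, and hence $\nu>1$ by (\ref{pos}). Let $F\subset F'$ be the part with $\nu\ge-\eta$, and let $E^\circ=E/F[1]$.

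Case 2, $\phi>1$. There is a similar sequence $0\to F'[1]\to E[-1]\to T\to0$. If $G$ is the first tilt factor of $F'$, then $G[1]$ is a subobject of $E[-1]$, whose phase is close to $0$. So $\Re Z^\beta(G)<0$, and hence $\nu(G)<-1$. Let $F$ be the quotient of $T$ formed by the tilt factors with $\nu\le\eta$, and let $E^\circ$ be the kernel of $E[-1]\to F$ in $\cA_\beta$.

In both cases $E^\circ$ is built from shifts of tilt semistable objects with $|\nu|\ge\eta$, and the sum of $|I_\beta|$ over them is at most $|I_\beta(E)|$. So (\ref{tilt}) gives (\ref{approx}).

Now let $n$ be $2$ or $3$. By (\ref{tilt}), the linear form $t=(1+2\eta)v_1^\beta-\alpha v_0$ is nonnegative on the tilt factors of $F$. By (\ref{approx}), $t(F)/r\to-v_1(w)$. Hence $v_1(w)\le0$.

Suppose $v_1(w)=0$ and $v_3(w)\le0$. Since $I_{-\alpha}=v_2+\alpha v_1$ vanishes on $w$, we have $v_2(w)=0$. Put $x=-v_0(w)$, so that $\alpha x=\lim v_1^\beta(F)/r\ge0$. If $x=0$, then (\ref{tilt}) and (\ref{approx}) give $\ch_1(w)=0$, so $Z(w)=-v_3(w)\ge0$, which is false. Thus $x>0$, and Lemma \ref{tiltmaps} gives
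\begin{equation}\label{homF}
\ch_1(w)=0,\qquad\hom(F,\cV)\ge xr-o(r).
\end{equation}
This finishes the proof for $n=2$.

Let $n=3$. In Case 2 the tilt factors of $F$ have $\nu>0>\nu(\cV)$, contrary to (\ref{homF}). So we are in Case 1 for large $j$. On each tilt factor of $F$ we have, by (\ref{tilt}),
\[
\Delta=(v_1^\beta-\alpha v_0)(v_1^\beta+\alpha v_0)-2v_0I_\beta\le Cv_1^\beta(t+\eta v_1^\beta).
\]
Since $t(F)=o(r)$ and $v_1^\beta(F)=O(r)$, the Cauchy-Schwarz inequality shows that the sum of $\sqrt\Delta$ over these factors is $o(r)$. Summing (\ref{bmt}), we obtain $v_3^\beta(F)\le\frac{\alpha^3}{6}xr+o(r)$, that is, $v_3(F)\le o(r)$. The quotient $E^\circ$ of $E$ has its $\sigma_\beta$-phases in $[\phi,1]$. Therefore, by (\ref{approx}),
\[
0\le c\,m(E^\circ)\le-\Re Z^\beta(E^\circ)=v_3(E)+v_3(F)+o(r)\le v_3(w)r+o(r).
\]
It follows that $v_3(w)=0$ and $m(E^\circ)=o(r)$. In particular $Z(w)=xZ(\cO_X[1])$. Finally $\hom(E,\cV[1])\ge\hom(F,\cV)-\ext^1(E^\circ,\cV[1])$, and we conclude by (\ref{homF}) and (\ref{rho}).
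\end{proof}

\begin{proof}[Proof of the Claim]
Put $p=(-v_1,v_3)$, and order $\R^2$ lexicographically. Lemma \ref{limit} says that $p\ge0$ on $\cC$, and that $p(w)=0$ forces $\Hom(E_j,\cV[1])\ne0$ for large $j$.

The stable factors of $S_i$ give limit classes, and $p(S_i)=0$. So $p$ vanishes on each of them. Let $G$ be a stable quotient of $S_i$ in $\cP(1)$. It has a nonzero map to some $S_l$, which is injective in $\cP(1)$. The composite $S_i\to G\to S_l$ is nonzero, so it is an isomorphism. Hence $S_i=G$ is stable, and it is a simple object of $\cA$.

Let $\cC^+\subset\cC$ be the set of limits of sequences with phases greater than $1$, and let $\cC'\subset\cC$ be the set of limits of sequences of ordinary objects. Both sets are compact, and $p>0$ on $\cC^+$. We show that $p>0$ on $\cC'$.

Suppose not, and let $E=E_j$ be ordinary objects whose limit class has $p(w)=0$. Since $\Hom(E,\cV[1])\neq0$, their phases are less than $1$. Hence $r=r_j\to\infty$, because stable objects of bounded mass have only finitely many classes. The map $E\to\bigoplus\Hom(E,S_i)^*\otimes S_i$ is surjective in $\cA$, and its target is the shift of a bundle of rank $\hom(E,\cV[1])$. So Lemma \ref{limit} gives exact sequences in $\cA$
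\begin{equation}\label{seq}
0\to E'\to E\to S'\to0,\qquad S'=\bigoplus S_i^{\oplus h_i},\qquad\sum h_i\rk V_i=xr+o(r),
\end{equation}
with $Z(E')=o(r)$.

We prove that $m(E')=o(r)$. Let $A\subset E'$ be the part with phases greater than $\frac12$, and put $D=E'/A$ and $E''=E/A$. Then
\[
[E'']+[D[1]]=[S'].
\]
The object $E''$ is a quotient of $E$, so its phases tend to $1$. We have $\Re Z(E'')\le0\le\Re Z(D)$, and both imaginary parts are $o(r)$. So $E''$ and $D$ have mass $O(r)$, and all but $o(r)$ of the mass of $D$ is carried by factors whose phases tend to $0$. After passing to a subsequence, $[E'']/r$ therefore converges to a nonnegative combination of elements of $\cC$, and $[D[1]]/r$ converges to a nonnegative combination of elements of $\cC^+$. These combinations are finite, since the convex hull of a compact set is compact. As $p(S')=0$, the second limit is zero. Hence $Z(D)$ and $Z(A)$ are $o(r)$. Each of $A$ and $D$ has its phases in an interval of length $\frac12$, so $m(E')=o(r)$.

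By (\ref{rho}), $\ext^1(S_i,E')=o(r)$. Some $h_i$ is at least $cr$, so (\ref{seq}) gives $\Hom(S_i,E)\ne0$ for large $j$. This is impossible, since $E$ is stable of phase less than $1$.

Thus $p>0$ on $\cC'$. The sets $\{v_3-\Lambda v_1>0\}\cap\cC'$ are open in $\cC'$, increase with $\Lambda$, and cover $\cC'$. So for some $\Lambda$ the form $\ell$ has a positive lower bound on $\cC'$, and the Claim follows from the definition of $\cC'$.
\end{proof}

\section{Proof of Corollary \ref{cy}}

Here $L=\cO_X$, so $\sigma$ is one of the $\sigma^X_{a,b}$, up to scale. There is a single object $S=\cO_X[1]$, and it is spherical. Write $T=T_{\cO_X}$. Take $R=2$, fix a small $\delta$, and write $\cP_\theta$ for the slicing of $\tau_{\delta,\theta}$.

Since $K(X)$ is countable, we can choose $\psi\in(0,1)$ such that no nonzero value of $Z_0$ lies on the line $\R e^{i\pi\psi}$. By (\ref{good}), ordinary stable objects have $Z_0\ne0$. As $\lambda$ is real, it follows that for $\theta=\psi-1,\psi,\psi+1$ the only stable objects with phase in $\psi+\mathbb Z$ are shifts of $S$. We show that
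\begin{equation}\label{tilts}
\cP_{\theta+1}(\psi,\psi+1]=\cP_\theta[\psi,\psi+1)\qquad\text{for }\theta=\psi-1,\ \psi .
\end{equation}
For small $t>0$, the chord from $\delta e^{i\pi(\theta+t)}$ to $\delta e^{i\pi(\theta+1-t)}$ is parallel to $e^{i\pi\psi}$. So Lemma \ref{heart} gives $\cP_{\theta+1-t}(\psi,\psi+1]=\cP_{\theta+t}(\psi,\psi+1]$. Letting $t\to0$, we see that every $E\in\cP_{\theta+1}(\psi,\psi+1)$ lies in $\cP_\theta[\psi,\psi+1]$. Let $S'$ be the shift of $S$ in $\cP_\theta(\psi+1)$. It lies in $\cP_{\theta+1}(\psi+2)$, so $\Hom(S',E)=0$, and $E\in\cP_\theta[\psi,\psi+1)$. The object $S'[-1]$ lies in both sides of (\ref{tilts}). So the first heart is contained in the second, and they are equal.

Let $\cH_-$, $\cH$ and $\cH_+$ be the hearts $\cP_\theta(\psi,\psi+1]$ for $\theta=\psi-1$, $\psi$ and $\psi+1$. The object $S$ is simple in $\cH$. By (\ref{tilts}), $\cH_+$ is generated by $S[-1]$ and all $E\in\cH$ with $\Hom(S,E)=0$. Likewise $\cH_-$ is generated by $S[1]$ and objects $E\in\cH$ with $\Hom(E,S)=0$.

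A standard computation now gives $T\cH_-=\cH_+$. First, $T(S[1])=S[-1]$. Next, let $E\in\cH$ satisfy $\Hom(E,S)=0$. By Serre duality, $\Ext^l(S,E)=0$ unless $0\le l\le2$. The evaluation map $\Hom(S,E)\otimes S\to E$ is injective. So the triangle $R\Hom(S,E)\otimes S\to E\to TE$ shows that $TE$ has $\cH$-cohomology only in degrees $0$ and $1$, and that the cohomology in degree $1$ is a sum of copies of $S$. Moreover $\Hom(S,TE)=\Hom(S[2],E)=0$. Hence $TE\in\cH_+$.

The stability conditions $\tau_{\delta,\psi\pm1}$ have the same central charge $Z_u$, where $u=-\delta e^{i\pi\psi}$. The central charge of $T\tau_{\delta,\psi-1}$ is
\[
Z'=Z_u\circ T^{-1}=Z_u+\chi(S,-)Z_u(S).
\]
The difference $Z'-Z_u$ takes values in $\R e^{i\pi\psi}$. It vanishes on $S$, and by (\ref{good}) its absolute value is at most $CK\delta|Z_u|$ on ordinary stable objects. So, for small $\delta$, the segment from $Z_u$ to $Z'$ lifts to a path starting at $\tau_{\delta,\psi+1}$. By Lemma \ref{heart}, the heart $\cH_+$ is constant along this path, so its end point is $T\tau_{\delta,\psi-1}$. Thus $T$ maps the connected component of $\sigma$ to itself. \hfill$\Box$

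\end{document}
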